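# On $k$-reflective complex analytic planar billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** A. Glutsyuk classified the complex analytic planar billiards that have an open set of quadrilateral orbits. We extend the classification to every number $k$ of reflections. Each such billiard reduces to a billiard of straight lines by cancellation, by symmetry in a line, and by commuting confocal conics. In particular, $k$ is even and the signed perimeter of the orbits vanishes. We deduce Ivrii's conjecture for all piecewise $C^\infty$ planar billiards, Weyl's two-term asymptotics for all bounded smooth planar domains, and the planar case of Plakhov's Invisibility Conjecture.

## 1. Introduction

V. Ivrii conjectured that the periodic trajectories of a smooth Euclidean billiard form a null set, and proved Weyl's two-term formula under this hypothesis [I]. The conjecture is known for period three [R, V], for period four in the plane [GK], for generic domains [PS], and for convex domains with globally analytic boundary (see [SV]). The recent survey [K] lists the general case as open. For projective billiards the analogous statement fails in every period $k\ge3$ [Go].

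Glutsyuk posed the complex version of the problem: classify the *$k$-reflective* billiards, that is, the $k$-tuples of holomorphic curves in $\mathbb{CP}^2$ with an open set of $k$-periodic orbits. He excluded $k=3$, and also all odd $k$ for algebraic mirrors avoiding the isotropic points [G2]. He solved the case $k=4$ for algebraic mirrors in [G1] and for analytic ones in [G3]. To our knowledge, no case $k\ge5$ had been settled. We treat all $k$.

### 1.1. Main result: classification of $k$-reflective billiards

Equip $\mathbb C^2$ with the complexified Euclidean form. Lines through the circular points $I,J=(1:\pm i:0)$ are *isotropic*.

Let a non-isotropic line $\ell$ cross a regular germ of holomorphic curve (the *mirror*) transversally, at a finite point with non-isotropic tangent (the *vertex*). A *reflection* is the germ of the map sending $\ell$ to its image under the symmetry in that tangent. A *chain* is a composable sequence of reflections
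$$\ell_0\mapsto\ell_1\mapsto\dots\mapsto\ell_m,$$
with mirrors $a_j$ and vertices $A_j$. All lines and vertices are functions of $\ell_0$, and we freely move $\ell_0$ to a nearby generic position.

The chain is *closed* if $\ell_m\equiv\ell_0$. Thus a billiard is $k$-reflective exactly when its mirrors carry a closed chain whose cyclically consecutive vertices are distinct. The *holonomy* of a chain is the isometry $\rho_m\cdots\rho_1$, where $\rho_j$ is the symmetry in $T_{A_j}a_j$.

The following moves do not change the map $\ell_0\mapsto\ell_m$.

- **(M1)** Delete two consecutive reflections whose vertices coincide identically.
- **(M2)** Replace consecutive mirrors $(\Lambda,a)$, where $\Lambda$ is a line, by $(a^\Lambda,\Lambda)$. Here $a^\Lambda$ is the mirror image of $a$ in $\Lambda$.
- **(M3)** Interchange two consecutive reflections from confocal conics (see Lemma 2.1).

The three types of 4-reflective billiards in [G3] express, respectively, (M2), a relation between four lines, and (M3).

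**Theorem 1.1.** *A chain is closed if and only if (M1)–(M3) transform it into a possibly empty chain of straight lines whose symmetries have product the identity. The holonomy of a closed chain is identically the identity.*

A *run* is a maximal string of consecutive mirrors that are confocal conics. A chain is *reduced* if no mirror is a line, (M1) does not apply, and equal conics within each run stand together. Subchains and reversals of reduced chains are reduced. Theorem 1.1 will follow from the next result.

**Theorem 1.2.** *The map $\ell_0\mapsto\ell_m$ of a nonempty reduced chain is never birational.*

These theorems settle Conjectures A and B of [G3, Section 6].

**Corollary 1.3.** *There are no $k$-reflective complex analytic planar billiards with $k$ odd. For no $k$ is there one whose mirrors all coincide with a single irreducible curve.*

Indeed, the holonomy has determinant $(-1)^k$. In the second statement the curve cannot be a line, so the chain would be reduced.

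**Theorem 1.4.**

1. *In a planar billiard with piecewise $C^\infty$ boundary, the periodic orbits have measure zero. For a given period $k$, a finite smoothness $C^{r(k)}$ suffices.*
2. *For a bounded planar domain $\Omega$ with $C^\infty$ boundary, the number of Dirichlet $(-)$ or Neumann $(+)$ eigenvalues below $\lambda$ is*
$$\frac{|\Omega|}{4\pi}\lambda\mp\frac{|\partial\Omega|}{4\pi}\sqrt\lambda+o(\sqrt\lambda).$$
3. *For a planar body with piecewise $C^\infty$ boundary, the rays that hit it and, after finitely many reflections, leave along their original oriented line have measure zero.*

Statement 3 is the planar case of [Pl, Conjecture 8.2].

### 1.2. The plan of the proof

We show that in a reduced chain each vertex is as independent of the preceding ones as it can be.

*Step 1: algebraic mirrors (Section 3).* Here independence means that the Galois group at each step is a full symmetric group. A failure makes two discriminants agree modulo squares. We localize this relation at one mirror. There it yields either a polynomial first integral, or an impossible bound on degree growth in a conic billiard. First integrals are excluded by the theorem of Bialy, Mironov and Glutsyuk (Theorem 2.3), our main external input.

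*Step 2: transcendental mirrors (Section 4).* Here independence means transcendence. We study a shortest dependent chain at the place where its first mirror becomes tangent to an edge.

*Step 3: real billiards (Section 5).* Ritt's theorem of zeros transfers the result to smooth mirrors.

The idea that a tangency must be matched by another degeneracy comes from [GK, G1, G3]. Billiards are treated as algebraic correspondences in [G1, W].

## 2. Preliminaries

### 2.1. Square classes and discriminants

For a field $F$, put $H(F)=F^*/F^{*2}$, and write $\alpha\sim\beta$ for equality in $H(F)$. A function is *odd* on a prime divisor if its order there is odd. We use the following fact repeatedly.

**(Q)** Let $F'/F$ be generated by one root of a polynomial of degree $n$ with Galois group $S_n$. The kernel of $H(F)\to H(F')$ is trivial for $n\ge3$, and is generated by the discriminant for $n=2$.

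Let $E=\mathbb C(\ell)$ be the function field of the dual plane. Classes in $H(E)$ correspond to square-free forms of even degree. Let $\Delta$ be the quadratic form vanishing on the two pencils of isotropic lines. The classes $1$ and $\Delta$ will be called *isotropic*.

The symmetry in the tangent at $A$ acts linearly on equations of lines. It depends rationally on $A$ and preserves $\Delta$. Hence the reflected line $\ell'$ satisfies $\Delta(\ell')\sim\Delta(\ell)$ in $E(A)$.

For an irreducible curve $a$ of degree $d\ge2$, the Galois group of $a\cap\ell$ over $E$ is $S_d$ [ACGH, III.1]. Denote the discriminant class by $D_a$. It is odd on the dual curve $a^*$, possibly on pencils through singular points of $a$, and nowhere else.

### 2.2. Confocal conics. Deduction of Theorem 1.1

Let $Q=0$ be the dual equation of a conic $a$, and put $\lambda=Q/\Delta$. The conics *confocal* with $a$ are the smooth conics $b$ with dual equation $\lambda=\mu$. For them $D_b\sim(\lambda-\mu)\Delta$. Classically, reflection from any of them preserves $\lambda$. Therefore
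$$D_b(\ell')\sim D_b(\ell)\quad\text{in }E(A),\qquad A\in a.\tag{2.1}$$

Reflections lift to *oriented* lines, that is, lines with a unit vector $\mathbf u$, by reflecting $\mathbf u$. In terms of the signed distance $r$ and the direction $u=\exp(i\theta)$, they preserve the area form $\omega=dr\wedge d\theta$. We need the Poncelet picture for all complex conics.

**Lemma 2.1.** *Each component of a generic level curve of $\lambda$ in the space of oriented lines is an open part of $\mathbb C$, $\mathbb C^*$ or an elliptic curve. Reflections from conics confocal with $a$ act on it by translations, and hence commute.*

**Proof.** Write
$$\lambda=\varepsilon r^2+r(b_+u+b_-u^{-1})+c_+u^2+c_0+c_-u^{-2}.$$
If $\varepsilon=0$, the form $\omega/d\lambda$ is proportional to $du/(b_+u^2+b_-)$. Otherwise a shift of the origin gives $b_\pm=0$, and the form is proportional to
$$du\big/\sqrt{(\lambda-c_0)u^2-c_+u^4-c_-}.$$
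In all cases this is the invariant form of one of the listed groups. The level curve is reducible only for circles, and then $r$ itself is preserved.

On a level curve the discriminant $(\lambda-\mu)\Delta$ is a square. So each branch of reflection is birational there. It preserves the invariant form, and is therefore a translation. $\square$

If a closed chain returns the vector $\mathbf u_0$, its *signed perimeter* is
$$L=\sum_j\langle A_{j+1}-A_j,\mathbf u_j\rangle=\sum_j\langle A_j,\mathbf u_{j-1}-\mathbf u_j\rangle,\tag{2.2}$$
with cyclic indices. The reflection law gives $dL=0$. The holonomy shifts $\ell_0$ along itself by $-L\mathbf u_0$.

**Proof of Theorem 1.1, assuming Theorem 1.2.** Given a closed chain, move all lines to the end by (M2). Shorten the remaining part as far as possible by (M1) and (M3), and then sort its runs. This part is now reduced, and its map is induced by an isometry. By Theorem 1.2 it is empty. The converse is clear.

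It remains to see that the moves preserve holonomy. For (M1) and (M2) this is immediate. For (M3), consider the closed commutator chain $a,b,a,b$. Its holonomy has determinant one and fixes $\mathbf u_0$, so it is the translation by $-L\mathbf u_0$. By (2.1), it is defined over $E(\sqrt{D_a},\sqrt{D_b})$. The vector $\mathbf u_0$ requires $\sqrt\Delta$, which is not in that field. Since $L$ is constant, $L=0$. $\square$

### 2.3. Degree growth in a conic billiard

Parametrize a conic $a$ by $t\in\mathbb P^1$ and put $X=\mathbb C(a\times a)$. The billiard map $T(t_0,t_1)=(t_1,t_2)$ is birational. The swap $\sigma$ of the two factors has fixed field $E$, and $\sigma T\sigma=T^{-1}$.

A *divisor of $X$* means an irreducible curve on some blow-up of $a\times a$. It is *horizontal* if $\lambda$ is nonconstant on it.

If $b$ is a nonlinear curve and is not a conic confocal with $a$, then a divisor over $b^*$ is horizontal and has infinite $T$-orbit. Otherwise the translation of Lemma 2.1 would have finite order on a generic level. Then $T$ would be periodic, whereas $(t_j-t_0)/(t_1-t_0)\to j$ near the diagonal.

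Let the roots of $R(t)$ be the four contact points of the tangents from $I$ and $J$, counted with multiplicity. On the pencil at $t_j$, use the coordinate $s=1/(t_j-t)$. Reflection is $s\mapsto s_I+s_J-s$. By harmonicity, $s_I$ is the mean of the values of $s$ at the two contact points belonging to $I$. Thus
$$\frac1{t_j-t_{j-1}}+\frac1{t_j-t_{j+1}}=\frac{R'(t_j)}{2R(t_j)}.\tag{2.3}$$
The possible multiplicities are $(1,1,1,1)$, $(2,1,1)$, $(2,2)$ and $(3,1)$. The last occurs exactly for *isotropic parabolas*, which touch the line at infinity at $I$ or $J$.

For these, take coordinates with metric $dz\,dw$ and write lines as $w=ez+q$, so that $\Delta\sim e$. Normalize the dual equation as $Q=e^2+\alpha q+\alpha_1e+\alpha_2$. Put
$$u^2=e,\qquad h^2=Q,\qquad \tau=h/u,\qquad\lambda=\tau^2.$$
The tangent at the vertex has slope $e+h$. So reflection preserves $\tau$ and sends $u$ to $u+\tau$. We write $u_j=u+j\tau$.

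After an isometry the parabola is $w=z^2$. With $t=z$ we then have
$$e=t_0+t_1,\qquad h=t_1-t_0,\qquad 2t_j=u_{j-1}u_j=e+(2j-1)h+j(j-1)\lambda.\tag{2.4}$$

**Lemma 2.2.** *Let $\Gamma$ be a horizontal divisor with infinite orbit, and let $\nu_j$ be the degree of $t_j$ on $\Gamma$. Suppose that $\nu_0=\nu_1\le1$ and $\nu_N=\nu_{N+1}\le1$ for some $N\ge2$.*

*(a) If $a$ is not an isotropic parabola, then either $\nu_0=\dots=\nu_{N+1}=0$, or $\Gamma$ is the graph of an involution.*

*(b) If $a$ is the parabola $w=z^2$ and $\nu_0=1$, then $e/h$ or $e+Nh$ is constant on $\Gamma$.*

**Proof.** (a) We first show that $2\nu_j\le\nu_{j-1}+\nu_{j+1}$. We may assume that $t_j$ is nonconstant. Horizontality then gives $t_{j\pm1}\not\equiv t_j$. If $R$ has simple roots, comparing degrees in (2.3) gives $4\nu_j\le2\nu_j+\nu_{j-1}+\nu_{j+1}$.

Otherwise put a double root at $\infty$, so that $R=t^2-s$. This point is $I$, $J$, or the contact point with the line at infinity. The function $\lambda$ is constant on the pencil through it, so $t_{j\pm1}\not\equiv\infty$. Equation (2.3) becomes
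$$t_j^2=t_{j-1}t_{j+1}+2s-s(t_{j-1}+t_{j+1})/t_j.$$
Counting orders at the poles of $t_j$ gives the inequality.

By convexity, $\nu_0=\dots=\nu_{N+1}$. Suppose they equal $1$. Then $t_0=g_-(t_1)$ and $t_2=g_+(t_1)$ for Möbius maps $g_\pm$. In type $(2,2)$ we have $t_1^2=t_0t_2$. So $t_1/t_0$ is constant and $T\Gamma=\Gamma$, which is excluded.

In the other types $R$ has at least three distinct roots. Use a generic coordinate $t$. The function $1/(t-g(t))$ has either one double pole, or two simple poles with residues $1/(1-g')$ summing to $1$. By (2.3), both $g_\pm$ are of the second kind, and some fixed point of $g_-$ is not fixed by $g_+$. The residue there cannot be $1$, so it is $1/2$. Hence $g_-$ is an involution.

(b) Consider a point of $\Gamma\cong\mathbb P^1$ at which one of $e,h,\lambda$ has a pole. By (2.4), the leading polar coefficient of $t_j$ is a nonzero polynomial in $j$. Since $h^2=e\lambda$, it is either constant or quadratic with roots differing by $1$. So at least two of $t_0,t_1,t_N,t_{N+1}$ have a pole of maximal order there. Thus there are at most two such points, and the poles are simple.

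If there is one point, then $e,h,\lambda$ are affine functions of a parameter. The identity $h^2=e\lambda$ forces them to be proportional.

If there are two, then $t_0,t_1$ are finite at one of them and $t_N,t_{N+1}$ are finite at the other. The function
$$e+Nh=t_N+t_{N+1}-N(t_{N+1}-t_N)$$
then has no poles. $\square$

### 2.4. Mirrors of degree at least three

The following is [G4, Theorem 1.25], which completes [BM]. We apply it to the dual curve, with absolute $\{\Delta=0\}$.

**Theorem 2.3** (Bialy–Mironov, Glutsyuk). *Let $a$ be an irreducible complex algebraic curve, not a line. Suppose that a nonconstant rational function on the dual plane has poles only on $\{\Delta=0\}$, and that for generic $A\in a$ its restriction to the pencil at $A$ is invariant under reflection. Then $a$ is a conic.*

Let $d=\deg a\ge3$ and $a\cap\ell=\{A^1,\dots,A^d\}$. For a rational function $\delta$ on the dual plane, let $\delta_i$ be its value on the line reflected at $A^i$.

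**Lemma 2.4.** *If $\delta_1\sim\delta_2$ in $E(A^1,A^2)$, then $\delta$ is isotropic. In particular, if $\delta_1\sim\gamma(\ell)$ in $E(A^1)$, then $\delta$ and $\gamma$ are both isotropic.*

**Proof.** Let the square-free form $U$ define the curves, other than the two isotropic pencils, on which $\delta$ is odd. Consider pairs $(A,\ell)$ with $A$ generic on $a$ and $\ell\ni A$ neither tangent at $A$ nor isotropic. Near such a pair, the maps to $\ell$ and to the reflected line are both local isomorphisms.

So the hypothesis has the following consequence. Over an irreducible curve in the dual plane, either all sheets consisting of such pairs are reflected into $\{U=0\}$, or none is. Let the square-free form $V$ define the curves having a sheet that is so reflected.

For generic $A$, and apart from the tangent line, reflection sends the zeros of $V$ in the pencil at $A$ onto the zeros of $U$. These zeros are simple. Reflection is an involution fixing the tangent, so it preserves the divisor of $UV$ on the pencil. Hence it preserves $UV$ up to sign. Theorem 2.3, applied to $(UV)^2/\Delta^{\deg UV}$, shows that $U$ is constant. The last assertion follows by conjugation and reversibility. $\square$

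**Lemma 2.5.** *Put $D=D_a$. If $d=3$, the class of $D_1D_2D_3\in E$ is not isotropic. If $d=4$, then $D_1D_2\not\sim D(\ell)$ in $E(A^1,A^2)$.*

**Proof.** First suppose that $a$ has a smooth inflection point $O$, with tangent $\ell_O$. In a projective chart at $O$ write $a$ as $y=x^r+\cdots$, with $r\in\{3,4\}$. On the pencil at the point with small abscissa $x$, write slopes as $\mu x^{r-1}$, and put $\zeta=1/(\mu-r)$.

As $x\to0$, the line to $I$ has $\mu\to\infty$, $0$ or $1$, according as $I\notin\ell_O$, $I\in\ell_O\setminus\{O\}$ or $I=O$. The same holds for $J$. So reflection tends to $\zeta\mapsto\zeta_0-\zeta$, where
$$\zeta_0\in\Big\{0,\ -\tfrac1r,\ -\tfrac1{r-1},\ -\tfrac2r,\ -\tfrac1r-\tfrac1{r-1}\Big\}.$$

Apart from the tangent at $x$, the lines of the pencil lying in $\{D=0\}$ are of two kinds.

- There are $r-2$ tangents at nearby points. Their limits $\zeta_i$ are $-4/9$ for $r=3$, and $(-22\pm\sqrt{-2})/72$ for $r=4$.
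- The others stay away from $\ell_O$, because $\ell_O$ meets $a$ in at most one further, simple, point. For them $\zeta\to0$.

Reflect a family of the first kind. We obtain a branch $C$ of a curve of lines, with $\zeta\to\zeta_0-\zeta_1$. The listed values show that its limit $\mu$ differs from $0,1,\infty$ and from the values of all tangents. So $C$ is not a pencil and is not contained in $\{D=0\}$.

A line of $C$ meets $a$ at $r$ simple points near $O$. Their limiting $\mu$-coordinates are the $r$ distinct solutions of
$$Y:=(\mu-1)^{r-1}/\mu^r=\mathrm{const}.$$
At one of these points the reflected line lies in $\{D=0\}$. This cannot hold at all of them, since only the $r-1$ values $\zeta_0-\zeta_i$ and $\zeta_0$ are available. So $D_1D_2$ is odd on some unramified sheet over $C$, where $D(\ell)$ is even. This proves the assertion for $d=4$.

For $d=3$, compare $Y=\zeta(2\zeta+1)^2/(3\zeta+1)^3$ at $\zeta_0$ and at $\zeta_0+4/9$. For the first three values of $\zeta_0$, the former is $0$ or $\infty$ and the latter is not. For the last two, the pairs of values are $(2/27,-50/27)$ and $(80/729,112/27)$. Hence exactly one $D_i$ is odd on $C$, as required.

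It remains to treat curves without smooth inflections. If $g$ is the geometric genus, Plücker's total inflection weight is $3(d+2g-2)$. A singular branch of type $(2,3)$, $(2,4)$ or $(3,4)$ has weight $2$, $3$ or $4$, and lowers the genus by at least $1$, $2$ or $3$ respectively. So the only such curve is a quartic with three ordinary cusps.

Its dual is a nodal cubic, so it has an ordinary bitangent. Monodromy along $a^*$ around the bitangent swaps the two residual intersection points of a tangent line. Hence $D_1D_2$ is even on the sheet over $a^*$ where $A^1,A^2$ are the residual points. But $D(\ell)$ is odd there. $\square$

## 3. Chains of algebraic mirrors

### 3.1. Main proposition and plan of the proof

Consider a reduced chain of algebraic mirrors. In this section, a maximal string of reflections from one conic counts as one *step*. Every other reflection is a step by itself. We number lines and mirrors by steps.

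Put $E_j=\mathbb C(\ell_j)$, and let $X_j$ be generated by the lines and vertices of step $j$. It is obtained from either $E_{j-1}$ or $E_j$ by adjoining one intersection point with $a_j$. Put
$$F_{i,j}=X_i\cdots X_j,\qquad F_{i,i-1}=E_{i-1}.$$

A *character* of a run is a possibly empty product of the discriminants of its conics. If no run ends at the step in question, the only character is $1$. A class is *admissible* if it is $D_b$ with $\deg b\ge3$, or a nonempty product of discriminants of distinct confocal conics.

**Proposition 3.1.** *The following hold for a reduced chain of $m\ge1$ steps.*

**(A)** *The Galois group of $a_m\cap\ell_{m-1}$ over $F_{1,m-1}$ is $S_n$. Here $n=\deg a_m$, except when $a_{m-1}=a_m$; then $A_{m-1}$ is fixed and $n=\deg a_m-1$. If $m\ge3$, or if $m=2$ and $a_1\ne a_2$, the splitting fields of $a_1\cap\ell_1$ and $a_m\cap\ell_{m-1}$ over $F_{2,m-1}$ are linearly disjoint.*

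**(B)** *Let $\gamma\in E_0$; or let $m\ge2$, let $a_1$ be a cubic, and let $\gamma\in X_1$. Suppose that $\delta$ is admissible and $\delta(\ell_m)\sim\gamma$ in $F_{1,m}$. Then $a_m$ is a conic, and $\delta$ is a product of discriminants of conics confocal with it.*

**(C)** *The kernel of $H(E_m)\to H(F_{1,m})$ consists of characters of the run ending at step $m$. If $a_m$ is a cubic, the kernel of $H(X_m)\to H(F_{1,m})$ consists of classes $\chi(\ell_{m-1})$. Here $\chi\in\{1,D_{a_m}\}$ if $a_{m-1}=a_m$, and otherwise $\chi$ is a character of the run ending at step $m-1$.*

Statement (B) implies Theorem 1.2 for algebraic mirrors. Indeed, if $E_m=E_0$, take $\gamma=D_b(\ell_m)$ for any cubic $b$.

We use induction on $m$, for all reduced chains at once. First we record a consequence of (A) and (B).

**Claim 1.** *Let a chain of $i<m$ steps continue to a reduced chain by a new step with mirror $b$. Suppose that $D_b(\ell_i)\sim\gamma$ in $F_{1,i}$, with $\gamma$ as in (B). If $\gamma\in E_0$, then $a_1,\dots,a_i,b$ are confocal conics, and $\gamma\sim D_b\chi$ in $E_0$ for a character $\chi$ of $a_1,\dots,a_i$. If $\gamma\in X_1$, the same holds for $a_2,\dots,a_i,b$, on the line $\ell_1$ and in the field $X_1$.*

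By (B), $a_i$ and $b$ are confocal. By (2.1) and (Q), $\gamma$ is equivalent in $F_{1,i-1}$ to $D_b$ or $D_bD_{a_i}$, evaluated at $\ell_{i-1}$. Repeat this argument. The factor $D_b$ never cancels, since different steps of a run have different conics.

**Proof of (A).** The cases $m=1$, and $m=2$ with $a_1=a_2$, follow from Subsection 2.1. In the other cases, both splitting fields have symmetric groups by induction. Every nontrivial quotient of a symmetric group maps onto its sign quotient. So if the fields are not disjoint, then
$$D_{a_1}(\ell_1)\sim D_{a_m}(\ell_{m-1})\quad\text{in }F_{2,m-1}.$$
For $m=2$ this gives $a_1=a_2$. For $m\ge3$, Claim 1 shows that all the mirrors are confocal and that $a_1=a_m$, contrary to reducedness. Disjointness implies the assertion about the Galois group. $\square$

**Proof of (C).** Suppose that a nontrivial class first becomes a square in $F_{j,m}$ as $j$ decreases. By (A) and (Q), the extension $F_{j,m}/F_{j+1,m}$ is quadratic, and the class equals $D_{a_j}(\ell_j)$ in $F_{j+1,m}$. If $F_{j+1,m}$ is the initial field ($j=m$, respectively $j=m-1$), we are done. Otherwise apply Claim 1 to the reversed chain. $\square$

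Let $\widehat X$ be the splitting field of $a_m\cap\ell_{m-1}$ over $E_{m-1}$, and put $P_j=\widehat XF_{j,m-1}$. The group $S_n$ from (A) acts on every $P_j$.

**Claim 2.** *A class in $H(P_j)$ is invariant under the alternating group $\mathfrak A_n$ if its image in $H(P_1)$ is.*

By (A) and (Q), the kernel of $H(P_j)\to H(P_{j-1})$ has order at most two. If the image of $\beta$ is invariant, then $g\mapsto g\beta/\beta$ is a homomorphism from $\mathfrak A_n$ to this kernel. It is therefore trivial. Induction on $j$ proves the claim.

We now prove (B). There are three cases: $n\ge3$, a repeated cubic, and a conic.

### 3.2. Case $n\ge3$

For the moment we use only that $\gamma\in F_{1,m-1}$. Let $A^1=A_m$, and let $A^2$ be one of its conjugates. By Claim 2, $\delta_1\sim\delta_2$ in $\widehat X$. Hence in $E_{m-1}(A^1,A^2)$ the product $\delta_1\delta_2$ is equivalent to $1$ or to $D=D_{a_m}$. Lemma 2.4 excludes $1$.

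The product is a square in $F_{1,m-1}(A^1,A^2)$, since both factors are equivalent to $\gamma$. For $n\ge4$, the class $D$ is not a square there. For a cubic, $D$ is already a square in $E_{m-1}(A^1,A^2)$. So the only remaining possibility is
$$a_{m-1}=a_m\text{ is a quartic},\qquad \delta_1\delta_2\sim D\ \text{ in }E_{m-1}(A^1,A^2).\tag{3.1}$$

By double transitivity we may apply (3.1) to the pair $A_m,A_{m-1}$. This gives
$$D(\ell_{m-1})\sim\gamma\,\delta(\ell_{m-2})$$
in $F_{1,m}$, and hence in $F_{1,m-1}$ by (Q). The right side lies in $F_{1,m-2}$. So the preceding argument applies to step $m-1$, with $\delta=D$. It gives $D_1D_2\sim D$, which contradicts Lemma 2.5.

### 3.3. Case of a repeated cubic

Let $a_{m-1}=a_m=a$ be a cubic. Number the points of $a\cap\ell_{m-1}$ so that $A^1=A_m$ and $A^3=A_{m-1}$. Taking the norm to $F_{1,m-1}$ shows that $\delta_1\delta_2\in X_{m-1}$ is a square there. By (C),
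$$\delta_1\delta_2\sim\chi(\ell_{m-2}),\qquad\text{and so}\qquad \delta_1\delta_2\delta_3\sim(\delta\chi)(\ell_{m-2})\quad\text{in }X_{m-1}.$$
Since $\delta_1\delta_2\delta_3\in E_{m-1}$, Lemma 2.4 shows that it and $\delta\chi$ are both isotropic.

Thus $\chi\ne1$. Also $\chi\neq D_a$, for otherwise $\delta=D_a$, contrary to Lemma 2.5. So $\chi$ is a nontrivial character of a run occupying steps $s,\dots,m-2$.

By (2.1), the field $B=F_{s,m-2}$ is a multiquadratic extension of $E_{m-2}$ containing $\sqrt\chi$. Put
$$\beta_\pm=\delta_1+\delta_2\pm2\sqrt{\delta_1\delta_2}\in BX_{m-1}.$$
Lemma 2.4 gives $\delta_1\ne\delta_2$. We have
$$\beta_\pm\delta_1=(\delta_1\pm\sqrt{\delta_1\delta_2})^2,\qquad \beta_+\beta_-=(\delta_1-\delta_2)^2\sim D_a(\ell_{m-1})\ \text{ in }X_{m-1}.$$
By (Q), one of $\beta_\pm$ is therefore equivalent in $F_{1,m-1}$ to $\gamma\in F_{1,m-2}$.

Apply Claim 2 to the first $m-1$ steps, with $\widehat X$ now belonging to step $m-1$. This class $\beta_\pm$ is $\mathfrak A_3$-invariant in $H(\widehat XB)$. The other is its conjugate under $\operatorname{Gal}(B/E_{m-2})$, which commutes with $\mathfrak A_3$. So their product $D_a(\ell_{m-1})$ is invariant as well. By Claim 2 it is invariant already in $H(\widehat X)$. This contradicts Lemma 2.4.

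### 3.4. Case of a conic

Let step $m$ consist of $l\ge1$ reflections from a conic $a$. Use the notation of Subsection 2.3, with $E=E_{m-1}$, so that $\delta(\ell_m)=\delta\circ T^l$. The norm of this element is a square in $F_{1,m-1}$. By (C),
$$(\delta\circ T^l)(\delta\circ T^{-l})\sim\chi\quad\text{in }E,\tag{3.2}$$
where $\chi$ is a character of the run ending at step $m-1$.

Suppose that the conclusion of (B) fails. Then $\delta$ is odd on a horizontal divisor over some $b^*$, and this divisor has infinite orbit. Within its $T^{2l}$-orbit, take the first and the last divisor on which $\delta$ is odd. By (3.2), $\chi$ is odd on two divisors $\Gamma$ and $T^N\Gamma$, where $N\in2l\mathbb Z_{>0}$ and some $T^j\Gamma$ with $0<j<N$ lies over $b^*$.

The conics of $\chi$ are not confocal with $a$. Otherwise $\chi$ would be equivalent in $X$ to a function of $\lambda$, because $\Delta\sim\lambda$ in $X$.

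Since $\chi$ is a norm modulo squares, each of its dual conics splits in $a\times a$ into two distinct curves exchanged by $\sigma$. Each of these *halves* has bidegree $(1,1)$, and is not the graph of an involution. Every other odd divisor of $\chi$ lies over a point of $a\times a$. So $\Gamma$ satisfies the hypotheses of Lemma 2.2. Part (a) of that lemma gives a contradiction, unless $a$ is an isotropic parabola.

### 3.5. Case of an isotropic parabola

Let $a$ be the parabola $w=z^2$. We solve (3.2) explicitly, and then take one more norm.

**Solving (3.2).** The class $\chi$ is odd on an even number of divisors in each infinite $T^{2l}$-orbit. So for each conic of $\chi$, one of its halves $\Gamma$ has an odd partner $T^N\Gamma$ with $N\in2l\mathbb Z_{>0}$. By Lemma 2.2(b), $\Gamma$ is $\{e+Nh=c\}$ or $\{e/h=x\}$.

Consider the second case. The map $T$ adds $1$ to $e/h$. Elements of $E=\mathbb C(\lambda,(e/h)^2)$ are even on $\{e/h=0\}$. The conics $e^2=x^2h^2$ with different $x^2$ are not confocal. Hence $x+N=-x$, and by (3.2) the class $\delta$ is odd at
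$$e/h=x+l,\ x+3l,\ \dots,\ -x-l.$$
This list must avoid $0$, so $x\in2l\mathbb Z$.

Thus in both cases, after renaming $N$, the conic is $(e-c)^2=N^2h^2$ with $N\in2l\mathbb Z_{>0}$. It is an isotropic parabola with normalized equation
$$h_c^2=Q_c=\frac{(e-c)^2-N^2h^2}{\kappa^2},\qquad \kappa=i\sqrt{N^2-1}.$$
Confocal conics of this form have the same $N$ and the same $c^2$. So $\chi=\prod_{c\in\mathcal C}Q_c$, where $\mathcal C$ consists of one number or of two opposite nonzero numbers.

The product of $u_{-j}u_{N-j}-c$ over $c\in\mathcal C$ and $j=0,2l,\dots,N-2l$ satisfies the same relation (3.2) as $\delta\circ T^l$, by telescoping. Their ratio has a $T^{2l}$-invariant class in $X=\mathbb C(\lambda)(e/h)$. So it is equivalent to a function of $\lambda$. Neither term is odd on a curve $\lambda=\mu\neq0,\infty$, so this function is $1$ or $\lambda\sim e$. Thus
$$\delta(\ell_m)\sim\epsilon\prod_{c\in\mathcal C}(e-c+Nh).$$
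Here $\epsilon\in E$ is the product of the factors with $j>0$, possibly multiplied by $e$.

Let the preceding run occupy steps $s,\dots,m-1$, and put $B=F_{s,m-1}$. We have
$$2(e-c+Nh)(e-c+\kappa h_c)=(e-c+Nh+\kappa h_c)^2.$$
So in $F_{1,m}$ the element $\gamma$ is equivalent to
$$\beta=\epsilon\prod_{c\in\mathcal C}(e-c+\kappa h_c)\in B.$$
Changing the sign of one $h_c$ multiplies the class of $\beta$ by $D_a$. By (Q) we may therefore assume that $\beta\sim\gamma$ in $F_{1,m-1}$.

Since $\gamma\in F_{1,s-1}$, the norm $\beta^\circ$ of $\beta$ from $B$ to $E_{s-1}$ is a square in $F_{1,s-1}$. By (C), $\beta^\circ$ is equivalent to a character. We show that this is impossible.

**The last norm.** Fix $c\in\mathcal C$, and use the coordinates $u$ and $\lambda'=Q_c/e$ on oriented lines. The run preserves $\lambda'$ and adds $\vartheta=\sum n_i\tau_i$ to $u$. Here the $n_i$ are nonzero integers, and the $\tau_i=\sqrt{\lambda'-\mu_i}$ are linearly independent over $\mathbb C$.

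Let $\mathcal O\subset\overline{\mathbb C(\lambda')}$ be the set of values of $u$ at which $\beta$ is odd. The odd set of $\beta^\circ$ is the sum modulo two of the sets $g(\mathcal O-\vartheta)$, where $g$ runs over all sign changes of the $\tau_i$.

Expand at $\lambda'=\infty$, and call $\lim u/\sqrt{\lambda'}$ the *slope* of a point $u$. Each $\tau_i$ has slope $\pm1$. We need two observations.

(i) *All zeros of $\epsilon$ have real slopes.* At a zero of nonzero slope, $\tau^2/u^2\to j^{-2}$ for some $0<j<N$. The assertion follows from
$$N^2\tau^2=(u-c/u)^2+(N^2-1)\lambda'.$$

(ii) *If a character has a zero of non-real slope $x$, then every finite nonzero slope of its zeros is $\pm x$.* At a point of finite nonzero slope $x$, the ratio $q/e^2$ tends to a fixed nonzero multiple of $x^{-2}-1$. For non-real $x$, a dual conic vanishing there has no terms $q^2$ or $qe$. So its equation begins $e^2+\alpha q$. The coefficient $\alpha$ is common to the confocal family, and it determines $x^2$.

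*Subcase $c=0$.* Here $\beta=\epsilon\,u(u+\kappa\tau_c)$. The set $\mathcal O$ consists of $-\kappa\tau_c$ and a symmetric set of real multiples of $\tau_c$ containing $0$. The images of the first point have non-real slopes and do not cancel. The largest real slope in the sum is positive and occurs once. This contradicts (ii).

*Subcase $c\ne0$.* The zeros of $e-c+\kappa h_c=u(u+\kappa\tau_c)-c$ are
$$\tfrac\kappa2(-\tau_c\pm\tau_{-c}).$$
If $\mathcal C=\{c,-c\}$, the common zero of the two factors cancels and leaves $\pm\frac\kappa2(\tau_c-\tau_{-c})$. In either case we have two distinguished points of $\mathcal O$.

Their images do not cancel one another, because the real parts of the coefficients of the $\tau_i$ determine $g$. Each image has a Galois conjugate of non-real slope. So by (i) it does not cancel with an image of a zero of $\epsilon$.

Choose $g$ so that $g\vartheta$ has slope $y\neq0$. If $\mathcal C=\{c\}$, the two images have slopes $-y$ and one of $\pm\kappa-y$. If $\mathcal C=\{c,-c\}$, their slopes are either $\kappa-y$ and $-\kappa-y$, or both $-y$. In the last event, another sign change supplies a non-real slope. Every possibility contradicts (ii).

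Proposition 3.1 is proved. $\square$

## 4. Transcendental mirrors: proof of Theorem 1.2

### 4.1. Jet fields

We again number single reflections. Choose generic orthonormal coordinates and write lines as $y=px+q$. Let $\mathcal M$ be the field of meromorphic germs in $\ell_0$. A bar over a field denotes its algebraic closure.

For a vertex $(x,y)$ on a nonlinear mirror, put $K=\mathbb C(x,y,y',y'',\dots)$. Primes denote derivatives in $x$ along the mirror. Let $E=\mathbb C(p,q)$ be the field of either adjacent line, and put
$$t=y'-p,\qquad\partial=\partial_p-x\partial_q.$$
Then $EK=K(p)$, and
$$\partial k=0,\qquad\partial_qk=k'/t\qquad(k\in K).\tag{4.1}$$

A transcendental mirror has an *order* $n=\operatorname{trdeg}K-1$, with $1\le n\le\infty$. For finite $n$ it satisfies a minimal algebraic differential equation of order $n$. The jets $x,y',\dots,y^{(n-1)}$ form a transcendence basis of $EK$ over $E$.

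A field containing $E$ is *differential* if it is stable under $\partial_p$ and $\partial_q$. It is *free* from $K$ if these jets stay algebraically independent over it.

**Lemma 4.1.** *(a) Let $x,y_1,\dots,y_r$ be indeterminates. Let $\Psi$ be algebraic over $\mathcal M(x,y_1,\dots,y_r)$, and let $(\partial_p-x\partial_q)\Psi=0$, the indeterminates being held fixed. Then $\Psi$ is algebraic over $\mathbb C(x,px+q,y_1,\dots,y_r)$.*

*(b) If the vertex coordinate $x$ is transcendental over a differential field $F\subset\mathcal M$, then $F$ is free from $K$.*

**Proof.** Near a generic point, $\Psi=\phi(x,px+q,y_1,\dots,y_r)$ with $\phi$ holomorphic. The function $\phi$ is algebraic in the $y_i$ and along each line of an open set of lines. Use two fixed slopes as coordinate directions. A holomorphic function algebraic in each variable separately is algebraic [BoM, Ch. IX], and this gives (a).

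For (b), apply (a) to the first jet that is algebraic over $F$ and the preceding jets. $\square$

### 4.2. The tangency valuation

Let $K$ be the jet field of a transcendental mirror, or an extension of it carrying the derivation $d/dx$. Let $F\subset\overline{\mathcal M}$ be a differential field, algebraically independent from $EK$ over $E$.

The $t$-adic valuation $v$ of $EK=K(t)$ is trivial on $K$. It is also trivial on $E$. Indeed, the residues $y'$ and $y-xy'$ of $p$ and $q$ are algebraically independent, because the dual curve is transcendental.

Complete these two residues to a transcendence basis of $K$ by a tuple $z$. When $n\ge2$ we include $x$ in $z$. Then $(z,t)$ is a transcendence basis of $EK$ over $E$. So $\overline{EK}$ embeds over $\overline E$ in the Puiseux series in $t$ with coefficients in $\overline{E(z)}$.

By independence, this extends to an embedding over $F$,
$$\overline{FK}\hookrightarrow\mathcal P.$$
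Here $\mathcal P$ is the field of Puiseux series in $t$ over $\overline{\mathcal M(z)}$, with $z$ and $t$ treated as new indeterminates. The derivations extend to $\mathcal P$ by (4.1). Since $\partial t=-1$ and $\partial_qt=y''/t$, for $h\ne0$ we have
$$v(\partial h)\ge v(h)-1,\qquad v(\partial_qh)\ge v(h)-2,\tag{4.2}$$
and *the second inequality is an equality if $v(h)\ne0$.*

A nearly tangent line meets the mirror at a second nearby point. Its abscissa is $x+\xi$, where $\xi=-2t/y''+\dots\in K[[t]]$. Passing to that point defines
$$\iota k=\sum_{i\ge0} k^{(i)}\xi^i/i!\quad(k\in K),\qquad \iota t=-t+O(t^2).$$
Substitution in $z$ and $t$ extends $\iota$ to an automorphism of $\mathcal P$ over $\overline{\mathcal M}$. It preserves $v$ and is the identity on residues. By (4.1) at the second point, it commutes with $\partial_p$ and $\partial_q$.

### 4.3. Independence of the mirrors

Let $K_j$ be the jet field of $a_j$, and put $F_{i,j}=E_{i-1}K_i\cdots K_j$. These are differential fields.

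**Proposition 4.2.** *In a reduced chain of $m\ge1$ reflections:*

*(a) if $a_m$ is transcendental, the abscissa of $A_m$ is transcendental over $F_{1,m-1}$;*

*(b) $E_m\ne E_0$.*

Statement (b) is Theorem 1.2. We prove both statements by induction on $m$.

**Variations.** Suppose that (a) holds for all subchains of some chain, in both directions. Let $F$ be the field of this chain and $\widetilde E$ the field of its last line. By Lemma 4.1(b), the jets of its transcendental mirrors form a transcendence basis of $F$ over $\widetilde E$.

Deform one transcendental mirror $a_j$ among the solutions of its minimal equation, or arbitrarily if its order is infinite. Keep the last line and all other mirrors fixed. Every algebraic relation in $F$ persists. So differentiation along the deformation gives a derivation $\eta:F\to\mathcal M$, which we call a *variation*. It kills $\widetilde E$ and commutes with the differential $d$ in the coordinates of the last line.

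The vertical velocity $f_j(x_j)$ of the mirror is an arbitrary solution of the linearized equation. On the contact form $dy_j^{(i)}-y_j^{(i+1)}dx_j$, the variation takes the value $f_j^{(i)}$. These forms, with $i$ less than the order of $a_j$, are a basis of the Kähler differentials $\Omega_{F/\widetilde E}$. Since Wronskians do not vanish, *a differential annihilated by all variations is zero*, even after extension of scalars.

On the line $\ell_{j-1}$, the variation is the Hamiltonian vector field of
$$g=\pm\frac{2f_j\,t}{(1+y'^2)\sqrt{1+p^2}}\tag{4.3}$$
for the area form $(1+p^2)^{-3/2}dp\wedge dq$. Here $y',p,t$ refer to $a_j$ and $\ell_{j-1}$. This is the usual variation of the generating function: twice the normal displacement times the sine of the angle with the mirror (cf. [Pe]).

For $f_j\neq0$ the function $g$ is nonconstant. So $\eta$ moves the first line and fixes the last. Thus (a) implies (b) when some mirror is transcendental. Otherwise (b) was proved in Section 3.

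**Proof of (a).** The case $m=1$ is clear. Suppose that (a) first fails for some $m\ge2$. Put $F=F_{2,m-1}$. Let $E,K,x,p,q,t,n$ refer to $\ell_1$ and $a_1$, and let letters with a tilde refer to $\ell_{m-1}$ and $a_m$.

The element $\tilde x$ is algebraic over $FK$, but by induction it is not algebraic over $F$. So $a_1$ is transcendental. By induction, $F$ is free from $K$ and from $\widetilde K$. If $x$ were transcendental over $F\widetilde K$, Lemma 4.1(b) would make $FK$ and $F\widetilde K$ independent over $F$, which they are not. Hence
$$\mathcal R:=\overline{FK}=\overline{F\widetilde K}.$$

**Claim 1.** *As functions of $\ell_0$, the coordinates $x$ and $\tilde x$ are functionally independent.*

Otherwise $\partial\tilde x=0$. Then $\tilde x=-\partial\tilde q/\partial\tilde p$ is a fractional linear function of $x$ over $F$. As $x$ is transcendental over $F$, the equation $\partial\tilde x=0$ holds with an arbitrary constant in place of $x$.

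This says that $\ell_1\mapsto\ell_{m-1}$ sends straight segments in the dual plane to straight segments. So the map is projective. By (b) for shorter chains, $m=2$. Then $\tilde x=x$, and (M1) applies, a contradiction.

**Claim 2.** *The order $n$ is finite.*

Suppose that $n=\infty$. Choose a shortest list $x,y',\dots,y^{(r)}$ such that $\tilde x$ is algebraic over the field $F'$ that it generates over $F$. By (4.1), $\partial\tilde x$ is algebraic over $F'$, while $\partial_q\tilde x$ involves the next jet and is transcendental over $F'$. But $\tilde x$ is killed by $\tilde\partial=\alpha\partial+\beta\partial_q$, where $\alpha,\beta\in F(x,\tilde x)$. Claim 1 gives $\beta\ne0$, a contradiction.

Embed $\mathcal R$ in $\mathcal P$ by the tangency valuation of $a_1$.

**Claim 3.** *The valuation $v$ is nontrivial on $\widetilde E\widetilde K$.*

Suppose that it is trivial. The ring generated by $F$ and $\widetilde E\widetilde K$ is stable under $\partial_q$, and $v\ge0$ on it. For $h$ in this ring, all $\partial_q$-derivatives of $h-\iota h$ therefore have positive valuation. By (4.2), $h=\iota h$.

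So $\iota$ fixes $F\widetilde K$ and preserves $\mathcal R$. In particular $\iota x$ is algebraic over $F(z,t)$. It is a series with coefficients in $\overline{E(z)}$. By linear disjointness it is therefore algebraic over $E(z,t)$, and hence over $K(p)$. The same holds for $\iota y=p\,\iota x+q$.

Thus $\xi$ and $\sum y^{(i)}\xi^i/i!$ are algebraically dependent over $K$. Evaluating the coefficients at a generic point of $a_1$ gives an algebraic equation for $a_1$. This is a contradiction.

Now let $\eta$ be a variation of the middle chain $a_2,\dots,a_{m-1}$. Since $F$ is free from $\widetilde K$, it extends to a derivation
$$\eta:\mathcal R\to\overline{\mathcal M(z,t)}\subset\mathcal P$$
that kills $\widetilde E\widetilde K$. This extension still commutes with $d$. For $k\in K$, applying $\eta$ to $dk=k'dx$ gives
$$d(\eta k-k'\eta x)=(\eta k'-k''\eta x)\,dx.$$
So $\eta k-k'\eta x$ is killed by $\partial$. By Lemma 4.1(a) it belongs to $\overline K$. In particular,
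$$f=\eta y-y'\eta x\in\overline K,$$
and $f$ solves the linearized equation of $a_1$.

Put $w=t\,\eta x=x\,\eta p+\eta q-f$, so that $v(w)\ge0$. The derivation $\eta-w\partial_q$ sends $F$, $K$ and $t$ into the valuation ring. Hence it lowers valuations by at most one.

If $v(w)=0$, then (4.2) shows that $\eta$ kills no element of nonzero finite valuation. This contradicts Claim 3. Writing square brackets for residues, we obtain
$$[x]\,\eta p+\eta q=[f]\in\overline{E(z)}.\tag{4.4}$$

**Claim 4.** *For every variation, $f=0$.*

*Case $n\ge2$.* Here $[x]=x$ is one of the indeterminates $z$. So (4.4) implies that $\eta p$ and $\eta q$ are algebraic over $E$.

Suppose that the middle chain has a transcendental mirror. Vary the first one, $a_j$, with $f_j\ne0$. The map $\ell_1\mapsto\ell_{j-1}$ is algebraic, so the Hamiltonian field of (4.3) is an algebraic vector field in $\ell_{j-1}$. In the notation of (4.3), with $\phi=\pm2f_j/(1+y'^2)$, the function
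$$\sqrt{1+p^2}\,\partial_qg=\phi'+\frac{\phi\,y''}{y'-p}$$
is thus algebraic in $(p,q)$. On the pencil through a generic point of $a_j$, it has a pole at the tangent line. The poles of an algebraic function lie on an algebraic curve, so $a_j^*$ is algebraic. This is a contradiction. Hence the middle chain has no transcendental mirrors, and the claim holds vacuously.

*Case $n=1$.* Now $z$ is empty. The solutions in $\overline K$ of the linearized equation form a complex vector space of dimension at most one. We may assume that it has a generator $f_0$. By (4.4), the fixed algebraic form
$$([x]\,dp+dq)/[f_0]$$
takes the constant value $f/f_0$ on each variation.

Transport this form to $\ell_{j-1}$, and take its symplectic dual. We get a vector field $Z=Z_1\partial_p+Z_2\partial_q$ with coefficients in $\overline{F_{2,j-1}}$. For every solution $f_j$, the function $h=Zg$ equals the constant $f/f_0$.

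The condition $dh=0$ is linear in the jets of $f_j$. It therefore holds when $f_j$ is replaced by a generic solution, whose initial jets are indeterminates. Adjoin this solution to $K_j$, and use the tangency valuation of $a_j$ over $\overline{F_{2,j-1}}$.

By (4.3), $v(g)=1$ and $v(g+\iota g)\ge2$. Write $Z=Z_1\partial+W\partial_q$, where $W=Z_1x_j+Z_2$.

- If $v(W)=0$, then $v(h)=-1$ by (4.2).
- If $v(W)>0$, then $h+\iota h=Z(g+\iota g)$ has positive valuation. Since $\iota$ fixes residues, $v(h)\ne0$.

In both cases $v(h)\ne0$. As $\partial_qh=0$, (4.2) forces $h=0$. Hence $f=0$, and Claim 4 is proved.

By Claim 4, the nonzero Kähler differential $\theta=dy-y'dx\in\Omega_{K/\mathbb C}$ vanishes in
$$\Omega_{\mathcal R/\widetilde E\widetilde K}=\mathcal R\otimes\Omega_{F/\widetilde E}.$$
Thus $\theta=\tilde\theta+c\,d\tilde p$ with $\tilde\theta\in\mathcal R\,\Omega_{\widetilde K/\mathbb C}$. Evaluation on $\tilde\partial$ gives $c=0$. So $K$ and $\widetilde K$ are algebraically dependent over $\mathbb C$.

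But by Claim 1 they consist of functions of two independent variables, and so they are linearly disjoint over $\mathbb C$. This contradiction proves Proposition 4.2. The proofs of Theorems 1.2 and 1.1 are complete. $\square$

## 5. Applications to real billiards

### 5.1. From analytic to smooth mirrors

We use Ritt's theorem of zeros in the form [PPR, Corollary 1]. *A nonzero, finitely generated differential $\mathbb C$-algebra with two commuting derivations has a unital differential homomorphism into the holomorphic functions on some domain in $\mathbb C^2$.* A related reduction for $k=4$, by Cartan prolongation, appears in [GK, G3].

**Proposition 5.1.** *For each $k$ there is a finite $r(k)$ with the following property. Take any $k$ arcs of class $C^{r(k)}$ in $\mathbb R^2$. Let $\mathcal Z$ be the set of oriented lines that return to themselves after successive transversal reflections from these arcs. Then the signed perimeter $L$ vanishes almost everywhere on $\mathcal Z$.*

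**Proof.** Consider unknown functions $A_j,\mathbf u_j$ of two variables, with $j$ taken modulo $k$, subject to
$$\langle\mathbf u_j,\mathbf u_j\rangle=1,\qquad\det(A_{j+1}-A_j,\mathbf u_j)=0,\qquad\langle dA_j,\mathbf u_{j-1}-\mathbf u_j\rangle=0.\tag{5.1}$$
Let $\omega_j$ be the coefficient of $\langle d\mathbf u_j\wedge dA_j\rangle$, the pullback of the area form by the $j$-th line. Put
$$G=L\prod_j\big(1-\langle\mathbf u_{j-1},\mathbf u_j\rangle\big)\,\omega_j.$$

Suppose that (5.1) has a holomorphic solution with $G\ne0$. Then each line is a local coordinate system, and each $A_j$ traces a curve. The vector $\mathbf u_{j-1}-\mathbf u_j$ is a non-isotropic normal to that curve, and the reflection is transversal. So the solution is a closed chain with $L\ne0$. This contradicts the triviality of holonomy in Theorem 1.1.

By Ritt's theorem, adjoining $G^{-1}$ to the differential algebra defined by (5.1) gives the zero ring. So some power of $G$ is a polynomial combination of finitely many derivatives of the equations (5.1). This identity depends only on $k$, and we take $r(k)$ large enough for it to make sense.

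For real arcs, $A_1,\dots,A_k$ and $\mathbf u_0,\dots,\mathbf u_{k-1}$ are locally $C^{r(k)-1}$ functions of the initial line. They satisfy (5.1) on $\mathcal Z$. A $C^1$ function has zero differential almost everywhere on its zero set. By iteration, all the required derivatives of (5.1) vanish almost everywhere on $\mathcal Z$, and hence so does $G$. The factors of $G$ other than $L$ do not vanish there, by transversality. $\square$

### 5.2. The conjectures of Ivrii, Weyl and Plakhov: proof of Theorem 1.4

Trajectories with a tangency or a corner hit form a null set. The remaining ones under consideration are covered by countably many itineraries of small arcs.

For a periodic billiard orbit, $L$ is its ordinary length, which is positive. So Proposition 5.1 gives statement 1.

Statement 2 follows from Ivrii's theorem [I]: the stated asymptotics holds for every bounded smooth domain whose periodic billiard trajectories have measure zero.

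For a ray as in statement 3, formula (2.2) gives
$$L=\sum_{j=1}^{k-1}|A_jA_{j+1}|\,\big(1-\langle\mathbf u_j,\mathbf u_0\rangle\big).$$
This is positive because $\mathbf u_1\ne\mathbf u_0$. Proposition 5.1 applies again. $\square$

## 6. Remaining questions

All results above are planar, and we do not prove Ivrii's conjecture in dimension three or higher. An extension of Section 3 would need a multidimensional analogue of Theorem 2.3. Our argument also gives no explicit value of $r(k)$. We do not know whether one finite smoothness suffices for all periods.
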